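# Equivalence and disjointness of determinantal measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an analogue of the theorems of Kakutani and Feldman–Hájek for determinantal measures. It covers integrable projection kernels on the line (discrete or continuous, Hermitian or $J$-Hermitian), weighted Bergman kernels in the plane and in the disc, and totally positive projection kernels. In a suitable gauge the Hellinger affinity of two measures of the same class equals $\det(1-(K-K')^2)^{1/4}$. In the first two classes the measures are equivalent if $K-K'$ is Hilbert–Schmidt of index zero in some gauge, and disjoint otherwise. The theorem applies to the point processes arising in harmonic analysis on the infinite-dimensional unitary group.

## Introduction

Given two probability measures on an infinite-dimensional space, one wants to tell from the data defining them whether they are equivalent or disjoint (mutually singular). Kakutani's theorem does this for product measures, and the Feldman–Hájek theorem does it for Gaussian measures. In harmonic analysis on big groups the question arises for determinantal measures. Borodin and Olshanski [BO] described the spectral measures of the generalized regular representations $T_{z,w}$ of $U(\infty)$ by explicit correlation kernels. Gorin [G] proved a disjointness theorem for these measures. He worked on the Gelfand–Tsetlin graph, noting that no method was available for reading disjointness from correlation functions. Olshanski [O1], [O2] later posed the general problem: can equivalence or disjointness of two determinantal measures be decided from their kernels?

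We solve this problem for three large classes of kernels. Let $X\subset\mathbb C$ be a locally compact set with a Radon measure $\mu$, split into two relatively closed parts $X_+$ and $X_-$. Put $\epsilon=\pm1$ on $X_\pm$ and $\Pi=1_{X_-}$. We identify functions with multiplication operators and write $\|\cdot\|_2$ for the Hilbert–Schmidt norm.

An orthogonal projection $K$ in $L^2(X,\mu)$ is *locally finite* if $\|(K-\Pi)1_\Lambda\|_2<\infty$ for every compact $\Lambda\subset X$. Let $k(x,y)$ be the kernel of $K-\Pi$. There is a unique probability measure $P_K$ on locally finite sets $\omega\subset X$ with correlation functions
$$\rho_n(x_1,\dots,x_n)=\det[\epsilon(x_i)k(x_i,x_j)],$$
where the diagonal entries are $\rho_1(x)=\int|k(x,y)|^2d\mu(y)$, see [L]. For $X_-=\emptyset$ this is the usual Hermitian case. A *gauge transformation* $K\mapsto uK\bar u$, where $|u|=1$, does not change $P_K$.

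We consider the following classes of locally finite projections.

**(I) Integrable kernels.** Here $X$ is closed in $\mathbb R\setminus\Sigma$, where $\Sigma\subset\mathbb R\cup\{\infty\}$ is a finite set containing $\infty$, and
$$(x-y)k(x,y)=A(x)B(y)-B(x)A(y).\tag1$$
The functions $A,B$ are real, measurable and linearly independent, and $(A,B)\ne(0,0)$ a.e. Examples are the sine, Airy, Bessel and de Branges kernels, the discrete sine and gamma kernels, and the hypergeometric kernel of [BO].

**(B) Bergman kernels.** Here $X=X_+$ is the plane or the unit disc, with area measure. The range of $K$ is $\{wF\in L^2: F\text{ holomorphic}\}\neq0$, where $w$ is any positive continuous function. Examples are the Ginibre process and the zeros of the Gaussian power series.

**(T) Totally positive kernels.** Here $X=X_+$ is closed in $\mathbb R$. A projection of finite rank belongs to the class if its range has a real basis with $\det[\phi_i(x_j)]\ge0$ for $x_1<\dots<x_N$. A general $K$ belongs to it if there are such $K_n$ with $\|(K_n-K)1_\Lambda\|_2\to0$ for all compact $\Lambda$. Examples are the Fermi projections of one-dimensional Schrödinger and Jacobi operators.

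The *Hellinger affinity* $\operatorname{Aff}(P,P')=\int\sqrt{dP\,dP'}$ vanishes exactly when $P$ and $P'$ are disjoint. If $K-K'$ is Hilbert–Schmidt, put
$$D(K,K')=\det\bigl(1-(K-K')^2\bigr)^{1/4},$$
and call $\dim\ker(K-K'-1)-\dim\ker(K-K'+1)$ the *index* of the difference. Otherwise put $D(K,K')=0$.

**Theorem 1.** *Let $K$ and $K'$ be kernels on the same space which both belong to one of the classes (I), (B), (T). Then*
$$\operatorname{Aff}(P_K,P_{K'})=\max_{|u|=1}D(K,uK'\bar u).\tag2$$
*In class (T) the maximum is attained at $u=1$. In classes (I) and (B) the measures are equivalent if $K-uK'\bar u$ is Hilbert–Schmidt of index zero for some $u$, and they are disjoint otherwise.*

Off the diagonal $|k(x,y)|^2=|\rho_2(x,y)-\rho_1(x)\rho_1(y)|$. Hence the inequality $\det(1-T)\le e^{-\operatorname{tr}T}$ gives a test which involves only two correlation functions.

**Corollary 2.** *Under the assumptions of Theorem 1,*
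$$\operatorname{Aff}(P_K,P_{K'})\le\exp\Bigl(-\tfrac14\iint_{x\ne y}\bigl(|k(x,y)|-|k'(x,y)|\bigr)^2d\mu\,d\mu\Bigr).$$
*In particular, the measures are disjoint if the integral diverges.*

The number $D(K,K')$ is the overlap of two fermion vacuum vectors, and $P_K$ is the squared modulus of such a vector. We show that within each class the phase lost in taking the modulus does not depend on the kernel, up to gauge.

The closest earlier work is Olshanski's paper [O2], from which we take the idea of recovering a fermion state from the measure. On a discrete space he obtained the Hilbert–Schmidt criterion for measures that he called perfect. He verified perfectness for discrete orthogonal polynomial ensembles and for some of their limits, including the discrete sine, Hermite, Laguerre and Jacobi kernels. He left the continuous case open.

Other results concern special pairs of measures, such as two Palm measures, or a measure and its image under a compactly supported transformation [O1], [B1], [OS], [BQ1], [BQ2]. We use the regularized multiplicative functionals of these papers, together with their relation to Palm measures. We also use the variance method for rigidity from [GP], [B2]. Our variance estimates need no growth or smoothness assumptions.

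Neretin [N] embedded $L^2(P_K)$ into the fermion Fock space in the Hermitian case. Along the way we show that, for class (I) and for Bergman kernels in the plane, the image is the whole subspace of charge zero.

Some restriction on the kernels is necessary: Theorem 1 and Corollary 2 are false for arbitrary projections. The Appendix contains a counterexample. It also treats the kernels of [BO], and determines which absolutely continuous increasing changes of variable preserve the measure class of the sine process.

## 1. Fermion Fock space, Palm measures, reduction to states

This section fixes notation and recalls standard facts. Inner products are linear in the first argument. The letter $\Lambda$ always denotes a compact subset of $X$.

Let $a^*(f)$, $a(f)$, $f\in L^2(X,\mu)$, satisfy the canonical anticommutation relations (CAR), with $a^*(f)$ linear in $f$. Let $K$ be the projection onto a subspace $H$. A nonzero vector is an *$H$-vacuum* if it is killed by $a^*(f)$ for $f\in H$ and by $a(f)$ for $f\perp H$. We need two facts, see [PS] and [PrS, Chapter 10].

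**(F1)** In any representation an $H$-vacuum generates an irreducible representation $\mathcal F_K$, which depends only on $K$. In it the $H$-vacuum is unique up to a scalar.

We denote the unit vacuum by $\Omega$ and its state by $\varphi_K$. The subspace $\mathcal F^0_K$ of *charge zero* is generated from $\Omega$ by the operators $a^*(f)a(h)$.

**(F2)** The space $\mathcal F_K$ contains a unit $H'$-vacuum $\Omega'$ if and only if $K-K'$ is Hilbert–Schmidt. In this case $|\langle\Omega,\Omega'\rangle|$ is the product of the cosines of the angles between $H$ and $H'$, which equals $D(K,K')$. Moreover, $\Omega'\in\mathcal F_K^0$ if and only if the index is zero.

Let $K$ be locally finite. We write $P_H=P_K$, or simply $P$. The operators $\psi(f)=a(f1_{X_+})+a^*(\bar f1_{X_-})$ also satisfy the CAR. Their number operator in $\Lambda$ has the finite mean $\|(K-\Pi)1_\Lambda\|_2^2$. Hence [BR, Theorem 5.2.14]
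$$\mathcal F_K=\textstyle\bigwedge L^2(\Lambda)\otimes\mathcal G_\Lambda.\tag3$$
Thus a vector is a sequence of antisymmetric $\mathcal G_\Lambda$-valued functions $\Phi(x_1,\dots,x_n)$, with squared norm $\sum\frac1{n!}\int\|\Phi\|^2$. We have $\psi(f)=\int\overline{f(x)}\psi(x)d\mu$, where $\psi(x)\Phi=\Phi(x,\cdot)$.

Multiplications by symmetric functions are consistent as $\Lambda$ grows. They define a projection-valued measure $E$ on configurations, through which functions of $\omega$ act in $\mathcal F_K$. This measure depends only on the representation and preserves the charge. Functions of $\omega\setminus\Lambda$ act in $\mathcal G_\Lambda$. By Wick's formula $\langle E(\cdot)\Omega,\Omega\rangle=P_K$; see [N], [AL].

By Hadamard's inequality the numbers of points in $\Lambda\cap X_\pm$ have all exponential moments. Put $S(f)=\sum_{t\in\omega}\epsilon(t)f(t)$. For real, bounded, compactly supported $f$ the formulas for $\rho_1$ and $\rho_2$ give
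$$\operatorname{Var}S(f)=\tfrac12\iint|f(x)-f(y)|^2|k(x,y)|^2d\mu\,d\mu=\tfrac12\|[f,K]\|_2^2=\|(1-K)fK\|_2^2.\tag4$$

For tuples $\mathbf x,\mathbf y$ put $\psi(\mathbf x)=\psi(x_n)\cdots\psi(x_1)$ and
$$Q_{\mathbf x,\mathbf y}=\langle E(\cdot)\psi(\mathbf x)\Omega,\psi(\mathbf y)\Omega\rangle,\qquad P^{\mathbf x}=Q_{\mathbf x,\mathbf x}.$$
Let $\lambda_\Lambda=\sum\frac1{n!}\mu^{\otimes n}$, restricted to distinct points and viewed as a measure on finite subsets of $\Lambda$. Let $\nu_\Lambda$ be the law of $\omega\setminus\Lambda$. By (3), $P$ has a density $p$ with respect to $\lambda_\Lambda\otimes\nu_\Lambda$. For $\mathbf x$ in $\Lambda$ the density of $P^{\mathbf x}$ is $p(\omega\cup\mathbf x)$, taken to be zero if $\omega$ meets $\mathbf x$. So $P^{\mathbf x}$ is the unnormalized reduced Palm measure.

A *tail* set or function is one which is unchanged by adding or removing finitely many points.

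**Lemma 3.** *For a tail set $\mathcal T$ the projection $E(\mathcal T)$ is $0$ or $1$. If $P_K$ and $P_{K'}$ are not disjoint, then they agree on tail sets.*

*Proof.* By (3), $E(\mathcal T)$ commutes with the irreducible representation. The second claim follows from the first. ∎

**Proposition 4.** *Let $K,K'$ be locally finite projections.*

(a) *$\operatorname{Aff}(P_K,P_{K'})\ge D(K,uK'\bar u)$ for every $u$.*

(b) *Suppose that for each $\Lambda$ some representation of the CAR over $L^2(\Lambda)$ contains unit vectors $\xi,\xi'$ which define the restrictions of $\varphi_K,\varphi_{K'}$ and satisfy $|\langle\xi,\xi'\rangle|\ge\alpha$. Then $D(K,K')\ge\alpha$.*

*Proof.* (a) We may assume that $u=1$ and that both vacua lie in $\mathcal F_K$. For any finite partition $\{\mathcal A_i\}$ of the configuration space,
$$|\langle\Omega,\Omega'\rangle|\le\sum_i\|E(\mathcal A_i)\Omega\|\,\|E(\mathcal A_i)\Omega'\|.$$
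The infimum of the right-hand side is the affinity.

(b) The local algebras have dense union, so $\|\varphi_K-\varphi_{K'}\|\le2\sqrt{1-\alpha^2}$. The two states are pure, so by (F2) this norm equals $2\sqrt{1-D(K,K')^2}$. ∎

## 2. Scheme of proof

By Proposition 4, to prove (2) it suffices to realize the two states by vectors whose overlap is the affinity. The natural candidates are the half-densities $\sqrt{P_K}$ and $\sqrt{P_{K'}}$. To make the CAR act on half-densities we need a rule for signs.

A *phase* is a measurable function $\theta(x,\omega)$ of modulus one such that
$$\theta(x,\omega\cup t)=s(x,t)\,\theta(x,\omega),\qquad\text{where } s(t,x)=-s(x,t).\tag5$$
It is defined for $\omega$ in a tail set and for $x\notin\omega$ outside a null set which depends only on the tail of $\omega$. We call $s$ the *exchange factor*.

We say that $K$ *has phase* $\theta$ if $P$ is carried by this tail set and for a.e. $x,y$
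$$\begin{aligned}Q_{x,y}&=\theta(x,\omega)\,\overline{\theta(y,\omega)}\,\sqrt{P^xP^y}&&\text{if }\epsilon(x)=\epsilon(y),\\ Q_{(x,y),\emptyset}&=\theta(y,\omega)\,\theta(x,\omega\cup y)\,\sqrt{P^{(x,y)}P}&&\text{if }\epsilon(x)\ne\epsilon(y).\end{aligned}\tag6$$
A gauge transformation multiplies $\psi(x)$, and hence $\theta$, by $u(x)^{\epsilon(x)}$.

**Proposition 5.** *If $K$ and $K'$ have phases with the same exchange factor, then (2) holds. If the phases coincide, the maximum is attained at $u=1$.*

*Proof.* By Proposition 4(a) we may assume that $P=P_K$ and $P'=P_{K'}$ are not disjoint. For each $x$ the ratio of the phases extends to a tail function of $\omega$. By Lemma 3 and Fubini's theorem, it depends only on $x$ on a tail set carrying both measures. So after a gauge transformation of $K'$ the phases coincide.

Let $\nu_\Lambda$ now be the sum of the two laws of $\omega\setminus\Lambda$. Identify $\xi\in L^2(\lambda_\Lambda\otimes\nu_\Lambda)$ with the antisymmetric functions
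$$\prod_{i<j}s(x_i,x_j)\prod_i\theta(x_i,\eta)\;\xi(\{x_1,\dots,x_n\}\cup\eta),\qquad x_i\in\Lambda,\quad\eta\subset X\setminus\Lambda.$$
This is a unitary map onto $\bigwedge L^2(\Lambda)\otimes L^2(\nu_\Lambda)$. By (5) the standard action of the CAR becomes
$$(\psi(x)\xi)(\omega)=\theta(x,\omega)\,\xi(\omega\cup x).\tag7$$
Viewed as spaces of half-densities, these $L^2$ spaces increase with $\Lambda$, and (7) does not depend on $\Lambda$. Hence the closure of their union carries a representation of the CAR over $L^2(X,\mu)$. It contains $\sqrt P$ and $\sqrt{P'}$.

Integrating (6), we see that $a^*(f)a(h)$ has the same expectation in $\sqrt P$ as in $\Omega$. This holds for compactly supported $f,h$, and then for all $f,h$ by continuity. So
$$\|a(f)\sqrt P\|^2=\langle Kf,f\rangle,\qquad\|a^*(f)\sqrt P\|^2=\langle(1-K)f,f\rangle,$$
which means that $\sqrt P$ is an $H$-vacuum. Likewise $\sqrt{P'}$ is an $H'$-vacuum. Their overlap is the affinity, and Proposition 4(b) applies. ∎

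**Proposition 6.** *Suppose that $K$ has a phase, and that the two measures under each square root in (6) are equivalent on the set $\{x,y\notin\omega\}$. Then $F\mapsto F\Omega$ maps $L^2(P_K)$ onto $\mathcal F^0_K$. Consequently $P_{K'}\ll P_K$ for every projection $K'$ such that $K-K'$ is Hilbert–Schmidt of index zero.*

*Proof.* Use the representation (7). Up to a scalar term, $a^*(f)a(h)$ acts by moving a point within $X_+$ or $X_-$, or by adding or removing two points of opposite signs. By assumption these moves preserve the set $\{p>0\}$ modulo null sets. So the space $L^2(P)\sqrt P$ is invariant, and it contains $\mathcal F^0_K$. The opposite inclusion holds because $E$ preserves the charge. The last claim follows from (F2). ∎

It remains to find the phases. For class (I) and for the plane, the phase is that of the divergent product $\prod_{t\in\omega}(t-x)^{\pm1}$. We regularize this product in Sections 3 and 4 and verify (6) in Section 5. For class (T) the phase is the parity of the number of points to the left of $x$. In the disc there is no scalar phase, but there is a vector-valued substitute which does not depend on the weight. These two cases are treated in Section 6.

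## 3. Multiplicative functionals

Let $d(x,y)=|x-y|/\sqrt{(1+|x|^2)(1+|y|^2)}$ be the chordal distance. In classes (I) and (B) a *test function* is a $d$-Lipschitz function; for the disc we also require that it vanish on the unit circle. In class (T) the test functions are the constants.

**Proposition 7 (about cutoffs).** *Let $K$ belong to one of the three classes. There are functions $0\le\chi_n\le1$ with compact support in $X$, equal to $1$ on any given compact set for large $n$, such that for every test function $f$*
$$\sum_n\|[(1-\chi_n)f,K]\|_2<\infty.$$

The proof is postponed to Section 4.

Call a function $g$ *admissible* if it is bounded on $X$ and bounded away from zero on $X_-$. If, in addition, $g=1$ off a compact set, put $\Gamma(g)=\prod_{t\in\omega}g(t)^{\epsilon(t)}$.

**Lemma 8.** *Let $M$ be the range of a locally finite projection $K_M$, with vacuum $\Omega_M$.*

(a) *The vector $\Gamma(g)\Omega_M$ is zero or a vacuum for the closure of $gM$.*

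(b) *For real, bounded, compactly supported $f$, under $P_M$,*
$$\log\mathbb E\,e^{S(f)}\le\mathbb E\,S(f)+\tfrac12e^{2\|f\|_\infty}\operatorname{Var}S(f).$$

*Proof.* On vectors with exponential moments, (3) gives
$$\Gamma(g)a^*(h)=a^*(gh)\Gamma(g),\qquad a(h)\Gamma(g)=\Gamma(g)a(\bar gh).$$
This proves (a).

Let $K_r$ be the projection onto $e^{rf/2}M$. By (a) and (4), the second derivative of $\log\mathbb E\,e^{rS(f)}$ in $r$ is $\|(1-K_r)fK_r\|_2^2$. Now
$$(1-K_r)fK_r=(1-K_r)e^{rf/2}\cdot(1-K_M)fK_M\cdot e^{-rf/2}K_r.$$
So the derivative is at most $e^{2\|f\|_\infty}\operatorname{Var}S(f)$ for $0\le r\le1$. ∎

Now let $g=g^\circ e^f$ be admissible, where $f$ is a test function and $g^\circ=1$ off a compact set. Put
$$Y_n=S(\chi_nf)-\mathbb E_{P_K}S(\chi_nf),\qquad\Gamma(g)=\Gamma(g^\circ)\exp\lim_nY_n.$$
By (4) and Proposition 7 the increments of $Y_n$ have summable norms in $L^2(P_K)$. So the limit exists on a tail set of full measure. On this set, adding a point $t$ multiplies $\Gamma(g)$ by $g(t)^{\epsilon(t)}$.

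**Lemma 9.** *If $K_M-K$ is Hilbert–Schmidt, then $\Gamma(g)\Omega_M\in\mathcal F_K$. This vector is zero or a vacuum for the closure of $gM$.*

*Proof.* By Lemma 3, $Y_n$ converges $P_M$-almost surely. By (4) its $P_M$-variances are bounded, and hence so are its means. Lemma 8(b) shows that $\Gamma(g^\circ)e^{Y_n}$ is bounded in $L^4(P_M)$. Therefore the vectors $\xi_n=\Gamma(g^\circ)e^{Y_n}\Omega_M$ converge in norm to $\Gamma(g)\Omega_M$.

Put $g_n=g^\circ e^{\chi_nf}$. For $h\in M$ we have $a^*(g_nh)\xi_n=0$, and $g_nh\to gh$. For $h\perp gM$ the function $h_n=e^{(1-\chi_n)\bar f}h$ is orthogonal to $g_nM$. So $a(h_n)\xi_n=0$, and $h_n\to h$. It remains to pass to the limit. ∎

## 4. Proof of the proposition about cutoffs

We use the following observation twice. Suppose that functions $0\le\eta_r\le1$ have compact support, are eventually $1$ on each compact set, and have bounded $\|[\eta_r,K]\|_2$. The commutators tend to zero strongly, hence weakly in the Hilbert–Schmidt class. By Mazur's theorem there are convex combinations $\chi_n$ of the $\eta_r$, $r\ge n$, with $\|[\chi_n,K]\|_2\le2^{-n}$.

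**Lemma 10.** *Let $K$ belong to class (I) or (B), and let $\gamma(t)=(t-t_0)/\delta$, where $t_0\in\mathbb R$ and $\delta>0$. Then*
$$\iint d(\gamma x,\gamma y)^2\,|k(x,y)|^2d\mu\,d\mu\le1.\tag8$$
*In class (I) the operator $(1-K)UK$ has rank one, where $U(t)=(t+i)/(t-i)$.*

*Proof.* The arguments are unaffected by the change of coordinate $\gamma$, so we omit it.

In class (I) the operator $[U,K]$ has kernel
$$-2i\,\frac{A(x)B(y)-B(x)A(y)}{(x-i)(y-i)}.$$
Since $A,B$ are independent, local finiteness implies that $A/(x-i)$ and $B/(x-i)$ are in $L^2$. So the rank is two. The blocks $(1-K)UK$ and $KU(1-K)$ are transposes of each other, because $K$ is real. Hence each has rank one, and $\|[U,K]\|_2^2\le2$. Finally, $|U(x)-U(y)|=2d(x,y)$.

In class (B), first replace $K$ by the projection $K_{N,R}$ onto $w1_{|t|<R}\cdot\{\text{polynomials of degree}<N\}$. Put $v_j=t^j/\sqrt{1+|t|^2}$. The positive operator $T=\sum_{j=0}^1v_jK_{N,R}\bar v_j$ has trace $N$ and rank at most $N+1$. Since $|\sum_jv_j(x)\overline{v_j(y)}|^2=1-d(x,y)^2$, the integral (8) equals
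$$N-\operatorname{tr}T^2\le N-\frac{N^2}{N+1}<1.$$
As $N\to\infty$, $K_{N,R}$ converges strongly to the Bergman projection $K_R$ of the disc $|t|<R$ with the same $w$. As these discs exhaust $X$, $K_R\to K$ strongly. Indeed, $K_Rh\to h$ for $h\in H$, and for any $h$ all weak limit points of $K_Rh$ lie in $H$. The integral (8) is a sum of squared Hilbert–Schmidt norms of commutators with the coordinate functions of a sphere. So it is lower semicontinuous under strong limits. ∎

*Proof of Proposition 7 for (I) and (B).* Consider class (I) or the plane; for the plane put $\Sigma=\{\infty\}$. Take a smooth compactly supported $0\le\eta\le1$ which equals $1$ near $0$. By (8) the functions
$$\eta_r(t)=\eta(t/r)-\sum_{t_0\in\Sigma\cap\mathbb R}\eta(r(t-t_0))$$
satisfy the hypotheses of the observation for large $r$. Pass to a subsequence of the resulting $\chi_n$ such that $\iint(1-\chi_n(x))^2d^2|k|^2\le4^{-n}$. The identity
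$$[(1-\chi_n)f,K]=(1-\chi_n)[f,K]-[\chi_n,K]f$$
then gives the claim.

In the disc let $\chi_n$ be radial, decreasing linearly from $1$ to $0$ between the radii $1-2\delta_n$ and $1-\delta_n$. Since $f$ vanishes on the circle, the functions $(1-\chi_n)f$ are uniformly Lipschitz. It suffices to choose $\delta_n\to0$ so that the part of (8) with $|x|>1-2\delta_n$ is at most $4^{-n}$. ∎

For class (T) put $c(J,J')=\iint_{J\times J'}|k|^2d\mu\,d\mu$. The next lemma says that two crossing pairs of arcs cannot both be strongly correlated. The four determinants in its proof resemble those in the entropy of two blocks of a spin chain [FC].

**Lemma 11.** *Let $K$ be totally positive, and let $J_1,\dots,J_4$ be consecutive arcs which partition $\mathbb R\cup\{\infty\}$. Then*
$$e^{-2c(J_1,J_3)}+e^{-2c(J_2,J_4)}\ge1.\tag9$$

*Proof.* Since $c$ is lower semicontinuous in $K$, we may assume that $K$ has finite rank $N$. Moving a left half-line to the right end, and multiplying all functions on it by $(-1)^{N-1}$, preserves total positivity. So we may assume $J_1<J_2<J_3<J_4$.

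Let $\phi_i$ be a real orthonormal basis of $H$ such that $\Phi(S)=\det[\phi_i(x_j)]\ge0$ for $S=\{x_1<\dots<x_N\}$. Let $T_j$ be the compression of $1_{J_j}$ to $H$. For signs $\beta,\beta'$ put
$$Z(\beta,\beta')=\bigl|\det(T_1+\beta'T_3+i\beta T_2+iT_4)\bigr|^2.$$

*Step 1: $Z(1,1)\le Z(-1,1)+Z(1,-1)$.* Define $R$ on $\mathbb C^2$ by $Re_1=e_2$, $Re_2=-e_1$. Let $G$ act in $L^2\otimes\mathbb C^2$ as $1,\beta R,\beta',R$ on the four arcs. Diagonalizing $R$, we see that $Z(\beta,\beta')$ is the determinant of the compression of $G$ to $H\otimes\mathbb C^2$. It therefore equals $\langle(\wedge^{2N}G)\Xi,\Xi\rangle$, where
$$\Xi=(\phi_1e_1\wedge\dots\wedge\phi_Ne_1)\wedge(\phi_1e_2\wedge\dots\wedge\phi_Ne_2).$$

The coordinates of $\Xi$ are $\Phi(S)\Phi(S')$. The operator $\wedge^{2N}G$ exchanges the parts of $S$ and $S'$ lying in $J_2\cup J_4$. Call the resulting sets $\tilde S,\tilde S'$. Only pairs in which these parts have the same size $m$ contribute. To find the sign, rearrange each set in the order $J_1J_3J_2J_4$, exchange the two blocks of size $m$, and restore the order. The exchange gives $(-1)^m$, which cancels the factor $(-1)^m$ from $Re_2=-e_1$. The rearrangements give $(-1)^{n_2n_3}$, where $n_j=|S\cap J_j|+|S'\cap J_j|$. Thus
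$$Z(\beta,\beta')=\iint\Phi(S)\Phi(S')\Phi(\tilde S)\Phi(\tilde S')\,(-1)^{n_2n_3}\beta^{n_2}\beta'^{\,n_3}\,dS\,dS'.$$
In the combination $Z(-1,1)+Z(1,-1)-Z(1,1)-Z(-1,-1)$ the signs add up to $4$ if $n_2$ and $n_3$ are both odd, and to $0$ otherwise. So this combination is nonnegative. Since $Z(-1,-1)\ge0$, Step 1 follows.

*Step 2: $Z(-1,1)\le e^{-2c(J_2,J_4)}Z(1,1)$.* Let $C$ be the compression of $K$ to $L^2(J_2\cup J_4)$. Put $\sigma=1_{J_4}-1_{J_2}$ and $W=((1-C)^2+C^2)^{1/2}\le1$. Then $Z(1,1)=\det W^2>0$, and
$$Z(-1,1)=|\det(1-C+i\sigma C)|^2=\det\bigl(W^2+i[\sigma,C]\bigr).$$
The ratio is $\det(1+Y)$, where $Y=iW^{-1}[\sigma,C]W^{-1}$. This operator is self-adjoint and has trace zero. Also $\|Y\|\le1$, because $W^2\pm i[\sigma,C]\ge0$. Finally,
$$\|Y\|_2^2\ge\|[\sigma,C]\|_2^2=8c(J_2,J_4).$$
Now use $\log(1+y)\le y-y^2/4$ on $[-1,1]$.

In the same way $Z(1,-1)\le e^{-2c(J_1,J_3)}Z(1,1)$. Together with Step 1 this gives (9). ∎

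*Proof of Proposition 7 for (T).* By (9), $c(J_2,J_4)\le\kappa(c(J_1,J_3))$, where $\kappa(v)=-\frac12\log(1-e^{-2v})$. This function is decreasing and integrable on $(0,\infty)$.

Let $I=[-r,r]$, and consider the finite measure $\tau=c(I,\cdot)$ on the complement of $I$. Put $f=1$ on $I$ and
$$f(x)=\min\bigl(1,\tau[x,\infty)\bigr)\ \text{ for }x>r,\qquad f(x)=\min\bigl(1,\tau(-\infty,x]\bigr)\ \text{ for }x<-r.$$
Order the complement of $I$ as an arc running from $r$ through $\infty$ to $-r$. Intervals below refer to this order $\prec$. There is a measure $\tau'\le\tau$ of mass at most $2$ such that $f(x)$ is the $\tau'$-mass of the closed interval between $x$ and $\infty$. Then $|f(x)-f(y)|\le\tau'[x,y]$ for $x\prec y$.

We claim that $\iint(f(x)-f(y))^2c(dx,dy)$, taken over unordered pairs, is bounded by an absolute constant. Pairs with one point in $I$ contribute at most $\tau\{f<1\}\le2$. For the other pairs use
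$$\tau'[x,y]^2\le3\bigl(\tau'\{x\}^2+\tau'\{y\}^2+\tau'(x,y)^2\bigr).$$
Since $c(\{x\},X)=P(x\in\omega)\le1$, the first two terms in the bracket contribute at most $\sum_x\tau'\{x\}^2\le2$. For the last term apply (9) to the arcs $I$, $\{x\prec s\}$, $[s,t]$, $\{y\succ t\}$:
$$\begin{aligned}\iint_{x\prec y}\tau'(x,y)^2c(dx,dy)&\le2\iint_{s\preceq t}c(\{x\prec s\},\{y\succ t\})\,\tau'(ds)\tau'(dt)\\&\le2\iint_{s\preceq t}\kappa(\tau'[s,t])\,\tau'(ds)\tau'(dt)\le4\int_0^\infty\kappa(v)\,dv.\end{aligned}$$
The last step uses $\tau'\{t\succeq s:\tau'[s,t]\le v\}\le v$. This proves the claim.

Since $f$ vanishes at infinity, $\eta_r=\max(2f-1,0)$ has compact support. These functions satisfy the hypotheses of the observation. ∎

## 5. Integrable kernels and Bergman kernels in the plane

In class (I) put $m(t)=t-i$. In the plane put $m(t)=t$ for $|t|\ge1$ and $m(t)=1$ for $|t|<1$. The function
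$$g_x(t)=\frac{t-x}{m(t)m(x)}$$
is antisymmetric in $x,t$. It is admissible for $x\in X_+$. Near $\Sigma$ it is the exponential of a test function, which we choose measurably in $x$.

Put $\Psi_x=\Gamma(g_x)^{\epsilon(x)}$. This function vanishes exactly when $x\in\omega$, and
$$\Psi_x(\omega\cup t)=g_x(t)^{\epsilon(x)\epsilon(t)}\,\Psi_x(\omega).$$

Let $H_0=H$. In class (I) put
$$H_{-1}=\{h\in H:Uh\in H\},\qquad H_1=H+UH.$$
By Lemma 10 the inclusions $H_{-1}\subset H_0\subset H_1$ have codimension one.

In the plane we need only $H_{-1}=\{mwF\in L^2:F\text{ entire}\}$. Its projection is locally finite, and $g_xH_{-1}=\{h\in H:h(x)=0\}$. Since $g_0=1$ off the unit disc, Lemma 8(a) and (F2) show that this projection differs from $K$ by a Hilbert–Schmidt operator.

So in both cases the vacua $\Omega_j$ of the spaces $H_j$ lie in $\mathcal F_K$.

**Lemma 12.** *There are measurable scalar functions $c_j\ne0$ such that*
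$$\psi(x)\Omega_j=c_j(x)\,\Psi_x\,\Omega_{j-\epsilon(x)}\tag{10}$$
*for a.e. $x$, whenever both vacua are defined.*

*Proof.* Let $x\in X_+$, $M=H_{j-1}$ and $M'=H_j$. Let $k_x=K_{M'}(\cdot,x)$ be the reproducing kernel of $M'$. Since $H\subset M'$, it is nonzero for a.e. $x$; in class (I) this follows from the assumptions on $A,B$. The vector $\psi(x)\Omega_j=a(k_x)\Omega_j$ is a vacuum for $M'\ominus k_x$. By Lemma 9 and (F1) it suffices to show that $\Psi_x\Omega_{j-1}\ne0$ and that $g_xM$ is dense in $M'\ominus k_x$. In the plane both statements are clear.

In class (I) we have $UM\subset M'$, and $g_x$ is a multiple of $U-U(x)$. Hence $g_xM\subset M'\ominus k_x$ for a.e. $x$. Suppose that its orthogonal complement in $M'$ has dimension at least two. Then the complement contains a nonzero $h\in M$, and $\langle Uh,h\rangle=U(x)\|h\|^2$. As $U$ is unitary, $Uh=U(x)h$. So $x$ is an atom and $1_{\{x\}}\in M\subset H$. This forces $k(x,y)=0$ for a.e. $y\ne x$, contrary to the assumptions on $A,B$. The same contradiction shows that $P_M(x\notin\omega)>0$, so $\Psi_x\Omega_{j-1}\ne0$.

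For $x\in X_-$, interchange $X_+$ and $X_-$ and replace $a^*(f)$ by $a(\bar f)$. This preserves $\psi$, $E$ and $\Psi_x$. It replaces each subspace by its annihilator for the bilinear form $\int fh\,d\mu$. The annihilators satisfy the same hypotheses, in the reverse order. ∎

*Proof of Theorem 1 for class (I) and for the plane.* Put
$$\theta(x,\omega)=\frac{c_0(x)\Psi_x(\omega)}{|c_0(x)\Psi_x(\omega)|}.$$
This is a phase with exchange factor $(g_x(t)/|g_x(t)|)^{\epsilon(x)\epsilon(t)}$, which does not depend on $K$. The first line of (6) follows from (10).

For $x\in X_+$ and $y\in X_-$, applying (10) twice gives
$$\begin{aligned}\psi(y)\psi(x)\Omega&=c_0(x)c_{-1}(y)\,g_x(y)^{-1}\,\Psi_x\Psi_y\Omega,\\ \psi(x)\psi(y)\Omega&=c_0(y)c_1(x)\,g_y(x)^{-1}\,\Psi_x\Psi_y\Omega.\end{aligned}$$
The vector $\Psi_x\Psi_y\Omega$ is nonzero. Indeed, the events $x\notin\omega$ and $y\notin\omega$ have positive probability, and they are nonnegatively correlated by the formula for $\rho_2$. Anticommutation now gives $c_{-1}(y)/c_0(y)=c_1(x)/c_0(x)$, so both sides are constant. Multiplying $\theta$ on $X_+$ by the phase of this constant, we obtain the second line of (6).

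Proposition 5 now gives (2). If the measures are not disjoint, then $D>0$ in some gauge, so the difference is Hilbert–Schmidt of index zero. Conversely, the formulas above verify the hypothesis of Proposition 6 for both kernels. So such a difference implies equivalence. ∎

## 6. Totally positive kernels and Bergman kernels in the disc

Now $X_-=\emptyset$. Put $k_x=k(\cdot,x)$. We use the versions $k(x,y)=\langle k_y,k_x\rangle$ and $\psi(\mathbf x)\Omega=a(k_{x_n})\cdots a(k_{x_1})\Omega$.

**Lemma 13.** *For tuples $\mathbf x,\mathbf y$ of length $n$,*
$$\det[Q_{x_i,y_j}]=P^{\,n-1}\cdot Q_{\mathbf x,\mathbf y},\tag{11}$$
*as an identity between densities with respect to any dominating measure.*

*Proof.* Write $k\binom{\mathbf x}{\mathbf y}=\det[k(x_i,y_j)]$. By Wick's formula and inclusion–exclusion, the image of $Q_{\mathbf x,\mathbf y}$ under $\omega\mapsto\omega\cap\Lambda$ has $\lambda_\Lambda$-density
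$$\sum_l\frac{\zeta^l}{l!}\int_{\Lambda^l}k\binom{\mathbf x,S,\mathbf t}{\mathbf y,S,\mathbf t}d\mathbf t\qquad\text{at }\zeta=-1.\tag{12}$$
The series is entire in $\zeta$ by Hadamard's inequality. For small $\zeta$, Fredholm's formula for minors shows that it equals $\det(1+\zeta K1_\Lambda K)\,L\binom{\mathbf x,S}{\mathbf y,S}$, where
$$L(x,y)=\langle(1+\zeta K1_\Lambda K)^{-1}k_y,k_x\rangle.$$
Sylvester's determinant identity gives (11) for these series, first for small $\zeta$ and then for all $\zeta$. Let $\Lambda\uparrow X$ and apply the martingale convergence theorem. ∎

*Proof of Theorem 1 for class (T).* Put
$$\mathcal N(\omega)=\lim_n\bigl(S(\chi_n)-\mathbb E\,S(\chi_n)\bigr)$$
on the tail set where the limit exists and is an integer. By Proposition 7, $\mathcal N=0$ almost surely. Adding a point increases $\mathcal N$ by one. So for a.e. $x,y$ the measures $P^x$ and $P^{(x,y)}$ are carried by $\{\mathcal N=-1\}$ and $\{\mathcal N=-2\}$. In particular $P$ and $P^{(x,y)}$ are disjoint. Then (11) with $\mathbf x=\mathbf y=(x,y)$ gives
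$$|Q_{x,y}|=\sqrt{P^xP^y}.$$

Next, the measure $(-1)^{\#(\omega\cap(x,y))}Q_{x,y}$ is nonnegative for a.e. $x<y$. For finite rank this holds because the density of $Q_{x,y}$ is $\Omega(x,\mathbf t)\Omega(y,\mathbf t)$, where $\Omega=\det[\phi_i(x_j)]$. In general, pass to a subsequence of the approximating kernels along which $k_{n,x}\to k_x$ for a.e. $x$. The densities (12) then converge in $L^1(\lambda_\Lambda)$ for every $\Lambda$, so the property is preserved.

It follows that $K$ has the phase
$$\theta(x,\omega)=\begin{cases}(-1)^{\#(\omega\cap[0,x))},&x\ge0,\\(-1)^{\mathcal N(\omega)+1+\#(\omega\cap(x,0))},&x<0.\end{cases}$$
Its exchange factor is antisymmetric, as one checks for the three positions of $x<t$ relative to $0$.

If $P_K$ and $P_{K'}$ are disjoint, the claim follows from Proposition 4(a). Otherwise the tail set $\{\mathcal N=\mathcal N'\}$ has positive, and hence full, measure for both. So the phases coincide, and Proposition 5 applies. ∎

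In the disc we shall meet the Szegő kernel. For $w=1$ its role in the conditional measures was found by Bufetov [B3].

*Proof of Theorem 1 for the disc.* Let $b_x(t)=(t-x)/(1-\bar xt)$, so that $b_xH=H\ominus k_x$. The function $\max(\log|b_x|,-1)$ is a test function. By Lemma 9, $\Gamma(|b_x|)\Omega$ is a vacuum for $|b_x|H$, which is a gauge transform of $b_xH$. Therefore $P^x=q(x,\cdot)P$, where $q(x,\cdot)$ is a positive multiple of $\Gamma(|b_x|)^2$. We have
$$q(x,\omega\cup t)=|b_x(t)|^2q(x,\omega).$$

Since $q>0$ for $x\notin\omega$, the measure $P$ is equivalent to $\lambda_\Lambda\otimes\nu_\Lambda$ for every $\Lambda$. By (3), the vectors whose spectral measures are absolutely continuous with respect to $P$ form an invariant subspace. It must be all of $\mathcal F_K$. So, by (F2) and symmetry, a Hilbert–Schmidt difference in some gauge implies equivalence, whatever the index. It remains to prove (2), and we may assume that $P$ and $P'$ are not disjoint.

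Let $L_\omega(x,y)=dQ_{x,y}/dP$. We have $P^{(x,y)}=|b_x(y)|^2q(x,\cdot)q(y,\cdot)P$, so (11) gives
$$|L_\omega(x,y)|^2=\bigl(1-|b_x(y)|^2\bigr)L_\omega(x,x)L_\omega(y,y).$$
The vector $\psi(x)\Omega/w(x)$ is holomorphic in $x$. Taking densities termwise in its Taylor series, we see that for a.e. $\omega$ the function
$$G(x,y)=(1-x\bar y)\,\frac{L_\omega(x,y)}{w(x)w(y)}$$
is a convergent power series in $x,\bar y$. The preceding identity reads $G(x,y)G(y,x)=G(x,x)G(y,y)$. Treating $x,\bar x,y,\bar y$ as independent variables, we find that $G$ has rank one. Thus
$$L_\omega(x,y)=\frac{F_\omega(x)\overline{F_\omega(y)}}{1-x\bar y},\qquad|F_\omega(x)|^2=(1-|x|^2)\,q(x,\omega),$$
where $F_\omega/w$ is holomorphic.

For each $x$ the ratio $q'/q$ is a tail function. So for $\min(P,P')$-a.e. $\omega$ the modulus of the meromorphic function $wF'_\omega/(w'F_\omega)$ does not depend on $\omega$. Here primes refer to $K'$. After multiplying $F'_\omega$ by a constant of modulus one, the function itself does not depend on $\omega$. After a gauge transformation of $K'$ we then have $F'_\omega/F_\omega>0$.

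Let $\sigma_x=(1,x,x^2,\dots)\in\ell^2$. For $x_j\in\Lambda$ put
$$\xi(x_1,\dots,x_n)=\sigma_{x_1}\wedge\dots\wedge\sigma_{x_n}\otimes\prod_jF_\omega(x_j)\,1_{\omega\cap\Lambda=\emptyset}\,\sqrt{P(d\omega)},$$
and define $\xi'$ in the same way. These are antisymmetric functions with values in one Hilbert space. By (11),
$$\langle\xi(\mathbf x),\xi(\mathbf y)\rangle=Q_{\mathbf x,\mathbf y}\{\omega\cap\Lambda=\emptyset\}=\langle\Omega(\mathbf x),\Omega(\mathbf y)\rangle_{\mathcal G_\Lambda}.$$
For tuples of different lengths all three terms vanish. So $\xi$ and $\xi'$ define the restrictions of $\varphi_K$ and $\varphi_{K'}$ to $\Lambda$. Since $F'_\omega/F_\omega>0$,
$$\langle\xi,\xi'\rangle=\int\lambda_\Lambda(d\mathbf x)\int_{\omega\cap\Lambda=\emptyset}\sqrt{P^{\mathbf x}P'^{\,\mathbf x}}=\operatorname{Aff}(P,P').$$
Proposition 4 completes the proof of Theorem 1. ∎

## 7. Appendix. Examples

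We begin with a source of totally positive kernels which need not be integrable.

**Proposition 14.** *Let $V$ be continuous and bounded below, and let $e$ not be an eigenvalue of $-d^2/dx^2+V$ in $L^2(\mathbb R)$. Then the spectral projection for $(-\infty,e)$ is totally positive. The same holds for essentially self-adjoint Jacobi matrices on $\mathbb Z$ with negative off-diagonal entries.*

*Proof.* Let $K_n$ be the corresponding projection for the Dirichlet restriction to $[-n,n]$. It is totally positive by the oscillation theorem [GK]. Strong resolvent convergence gives $K_n\to K$ strongly, which suffices on $\mathbb Z$. On the line we also have $\|(K_nh)'\|\le C\|h\|$. So $\|K_ne_j\|\le C_\Lambda/j$ for the cosine basis $e_j$ of an interval $\Lambda$. Dominated convergence gives $\|(K_n-K)1_\Lambda\|_2\to0$. ∎

For the sine process, Bufetov [B1] proved quasi-invariance under compactly supported diffeomorphisms, and gave sufficient conditions for multiplicative perturbations. We obtain exact conditions.

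**Corollary 15.** (a) *Let $K$ be the sine kernel. Let $F$ be an increasing homeomorphism of $\mathbb R$ such that $F$ and $F^{-1}$ are locally absolutely continuous. Put*
$$K_F(x,y)=\sqrt{F'(x)F'(y)}\,K(F(x),F(y)).$$
*If $K-K_F$ is Hilbert–Schmidt of index zero, then $F$ preserves the measure class of $P_K$. Otherwise it maps $P_K$ to a disjoint measure.*

(b) *Let $K$ be totally positive, and let $g$ be bounded between two positive constants. Then $P_{gH}$ and $P_H$ are disjoint if and only if $\iint(g(x)-g(y))^2|k(x,y)|^2d\mu\,d\mu=\infty$.*

*Proof.* (a) The measure $P_{K_F}$ is the image of $P_K$ under $F^{-1}$, and both kernels are totally positive. So the second claim follows from Theorem 1. The first follows from Proposition 6, applied to $K_F$ and to $K_{F^{-1}}$.

(b) The projection onto $gH$ is $gK(1-K+Kg^2K)^{-1}Kg$. This expression is continuous under the convergence defining (T), so the projection is totally positive. The space $gH$ is the graph of the bounded operator $(1-K)gK(KgK)^{-1}:H\to H^\perp$. Hence $D>0$ exactly when $(1-K)gK$ is Hilbert–Schmidt. ∎

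We now return to $T_{z,w}$, where $z,w\notin\mathbb Z$ and $\Re(z+w)>-1/2$. We use the following results of [BO], which are summarized in [BD, §§1–2].

The spectral measure maps to a determinantal measure on $X=\mathbb R\setminus\{\pm\frac12\}$, with $X_-=(-\frac12,\frac12)$. Its correlation kernel is $\epsilon(x)k(x,y)$, where $k$ has the form (1) with explicit hypergeometric functions $A,B$. The kernel $k$ is the locally uniform limit of the rescaled kernels $k_N$ of lattice projections of class (I). These are Christoffel–Darboux projections, up to signs. The rescaled lengths of the longest rows of the two Young diagrams converge in law, so no particles escape to $\infty$.

The connection formula for ${}_2F_1$, applied to [BD, (0.1)], gives for $x,y>0$
$$\lim_{\delta\to0}\delta\,k(\tfrac12+\delta x,\tfrac12+\delta y)=\frac{2|\sin\pi z|^2}{\pi\sinh(2\pi\Im z)}\cdot\frac{\sin(\Im z\,\log(x/y))}{x-y}.\tag{13}$$
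For real $z$ the right-hand side is understood by continuity. The same formula with $w$ holds to the left of $-\frac12$.

**Proposition 16.** *The operator $K=\Pi+k$ is a projection. Thus it belongs to class (I).*

*Proof.* As a weak limit of projections, $K$ satisfies $K-K^2\ge0$. The trace of $K-K^2$ on $\Lambda$ equals $\int_\Lambda\rho_1-\iint_{\Lambda\times X}k^2$, and the analogous quantity for $k_N$ is zero. So it suffices to show that no part of $\iint_{\Lambda\times X}k_N^2$ escapes to $\Sigma=\{\pm\frac12,\infty\}$.

The part over a neighbourhood of $\infty$ is at most the mean number $\bar n$ of particles there. The probability of finding no particles there is at most $e^{-\bar n}$. So $\bar n$ is uniformly small for small neighbourhoods.

Write $k_N$ in the form (1), taking for $A_N,B_N$ multiples of $(x-y_i)k_N(x,y_i)$, where $y_1\ne y_2$ and $k(y_1,y_2)\ne0$. These functions converge locally uniformly to a pair $A,B$ for $k$. They are bounded in $L^2$ near $\frac12$.

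Suppose that some mass escapes to $\frac12$. Then along a subsequence the Gram matrices of $A_N,B_N$ on intervals $O_N$ shrinking to $\frac12$ have a nonzero limit. By (8) with $t_0=\frac12$ and $\delta=\operatorname{dist}(\Lambda,\frac12)$,
$$\limsup_N\iint_{\Lambda\times O_N}k_N^2\le2\qquad\text{for every }\Lambda.$$
Passing to the limit, we find a nonzero linear combination of $A,B$ which stays in $L^2$ after division by $x-\frac12$. We may assume that it is $B$. Then (1) shows that $k$ is square integrable on the region $0<2(y-\frac12)<x-\frac12<1$. But by (13) every small dyadic scale contributes to this integral an amount bounded away from zero. This is a contradiction. The point $-\frac12$ is treated in the same way. ∎

Thus Theorem 1 applies to all these processes. For example, (13) and Corollary 2 show that the spectral measures are disjoint as soon as the pairs $(|\Im z|,|\sin\pi z|)$ differ. This derives the theorem of [G], for parameters in general position, directly from the correlation functions.

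Finally, we show that the theorem fails for arbitrary projections. Let $K(\alpha)$ be the projection in $\mathbb C^4$ onto the graph of
$$L=\begin{pmatrix}1&1\\1&-e^{i\alpha}\end{pmatrix}.$$
The six two-point configurations have probabilities proportional to $1,1,1,1,1,2+2\cos\alpha$. The entry $K(\alpha)_{12}$ is the off-diagonal entry of $(1+L^*L)^{-1}$, and its modulus is asymptotic to $|\alpha|/9$ as $\alpha\to0$.

Put $K=\bigoplus_nK(0)$ and $K'=\bigoplus_nK(n^{-1/2})$. The probabilities in the $n$th blocks differ by $O(1/n)$, so $P_K$ and $P_{K'}$ are equivalent by Kakutani's theorem. However, the integral in Corollary 2 diverges, and $K-uK'\bar u$ is not Hilbert–Schmidt for any $u$.

## References

[AL] M. G. A. Alshehri, E. Lytvynov, Particle-hole transformation in the continuum and determinantal point processes, arXiv:2208.10900.

[BD] A. Borodin, P. Deift, Fredholm determinants, Jimbo–Miwa–Ueno tau-functions, and representation theory, arXiv:math-ph/0111007.

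[BO] A. Borodin, G. Olshanski, Harmonic analysis on the infinite-dimensional unitary group and determinantal point processes, Ann. of Math. 161 (2005).

[BR] O. Bratteli, D. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, Springer, 1997.

[B1] A. Bufetov, Quasi-symmetries of determinantal point processes, arXiv:1409.2068.

[B2] A. Bufetov, Rigidity of determinantal point processes with the Airy, the Bessel and the Gamma kernel, arXiv:1506.07581.

[B3] A. Bufetov, The conditional measures for the determinantal point process with the Bergman kernel, arXiv:2112.15557.

[BQ1] A. Bufetov, Y. Qiu, Determinantal point processes associated with Hilbert spaces of holomorphic functions, arXiv:1411.4951.

[BQ2] A. Bufetov, Y. Qiu, $J$-Hermitian determinantal point processes: balanced rigidity and balanced Palm equivalence, arXiv:1512.07553.

[FC] M. Fagotti, P. Calabrese, Entanglement entropy of two disjoint blocks in XY chains, J. Stat. Mech. (2010), P04016.

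[GK] F. Gantmacher, M. Krein, *Oscillation Matrices and Kernels and Small Vibrations of Mechanical Systems*, AMS Chelsea, 2002.

[GP] S. Ghosh, Y. Peres, Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues, Duke Math. J. 166 (2017).

[G] V. Gorin, Disjointness of representations arising in harmonic analysis on the infinite-dimensional unitary group, arXiv:0805.2660.

[L] E. Lytvynov, Determinantal point processes with $J$-Hermitian correlation kernels, Ann. Probab. 41 (2013).

[N] Yu. Neretin, Determinantal point processes and fermionic Fock space, arXiv:math-ph/0505041.

[O1] G. Olshanski, The quasi-invariance property for the Gamma kernel determinantal measure, arXiv:0910.0130.

[O2] G. Olshanski, Determinantal point processes and fermion quasifree states, arXiv:2002.10723.

[OS] H. Osada, T. Shirai, Absolute continuity and singularity of Palm measures of the Ginibre point process, Probab. Theory Related Fields 165 (2016).

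[PS] R. Powers, E. Størmer, Free states of the canonical anticommutation relations, Comm. Math. Phys. 16 (1970).

[PrS] A. Pressley, G. Segal, *Loop Groups*, Oxford University Press, 1986.
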